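\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Sph}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\TMF}{\mathsf{TMF}}
\newcommand{\tmf}{\mathsf{tmf}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tI}{\widetilde{I}}
\newcommand{\Gk}{\mathrm{G}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sp}{Sp}

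\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title{On periodic families in almost all stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many $v_2$-periodic families in the $2$-primary stable homotopy groups of spheres which vanish in topological modular forms, with periods short enough that almost every degree $d\equiv 0,6$ modulo $8$ meets at least $c\log d$ linearly independent families. The construction works at every height and every prime. It shows that the $p$-rank of the $d$th stable stem exceeds any given power of $\log d$ for a set of degrees $d$ of density one. It follows that the dimensions in which the sphere has a unique smooth structure have density zero. The main tool is a linear bound for the periods in the Hopkins--Smith periodicity theorem.
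\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The stable homotopy groups of spheres $\pi_d\Sph$ are finite for $d>0$ and have been computed in a range of degrees. Beyond that range it is hard to show that a given stem is nonzero. Most of what is known comes from \emph{periodic families}, which are produced by iterating a self map of a finite complex. Adams \cite{adams} found the $v_1$-periodic families, and Smith \cite{smith} and Miller--Ravenel--Wilson \cite{MRW} found the first families of heights two and three at large primes. Hopkins--Smith \cite{HS} proved that suitable self maps exist at every height. Their theorem does not bound the periods, so it says little about which degrees the resulting families occupy.

At the prime $2$ and height two, the known periods come from computations with the spectrum $\TMF$ of topological modular forms. The $v_2^{32}$-self maps of \cite{BHHM1,BMQ} generate the $192$-periodic families detected by $\TMF$, and families which vanish in $\TMF$ were found in \cite{BHHM2,BBQ,BQ}. The strongest result of the second kind is due to Carrick--Davies \cite[Th.A]{CD}. They exhibit $125$ nonzero $v_2^{32}$-periodic families with trivial image in $\pi_\ast\TMF$, of order at most $8$, in nineteen congruence classes of degrees modulo $192$. A finite list of families can only contribute a bounded rank to each stem.

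\subsection{Main results}
Our first theorem gives an infinite list of such families, dense enough that its contribution to a typical stem is unbounded.

\begin{theoremalph}\label{thm:A}
Let $p=2$. For each $i\geq 1$ there are powers of two $m_i$ and $C_i$, with $m_1=4$, such that the following hold.
\begin{enumerate}
\item For every positive multiple $j$ of $m_i$ and every power of two $n\geq C_i j$, there is a nonzero $v_2^n$-periodic family
\[\beta_{sn/j,i}\in\pi_{6sn-2j-2}\Sph,\qquad s\geq 1,\]
of elements of order exactly $2^i$. For $i=1$ there is a second nonzero $v_2^n$-periodic family $\beta_{sn/j-1}\in\pi_{6sn-2j}\Sph$. All of these elements have Adams--Novikov filtration $2$ and map to zero in $\pi_\ast\TMF$.
\item There are $c,\delta>0$ with the following property. For all but $O(X^{1-\delta})$ of the degrees $d\leq X$ congruent to $0$ or $6$ modulo $8$, the families with $i=1$ have at least $c\log d$ members in $\pi_d\Sph$ which are linearly independent on the Adams--Novikov $E_\infty$-page.
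\end{enumerate}
\end{theoremalph}

Part (2) concerns $48$ congruence classes modulo $192$, of which $43$ do not occur in \cite[Th.A]{CD}. The other degrees are reached by going up in height. Put $(m,q)=(4,8)$ if $p=2$, and $(m,q)=(1,2p-2)$ if $p$ is odd. Thus $q$ is the degree of Adams' self map $v_1^m$ of $\Sph/p$.

\begin{theoremalph}\label{thm:B}
Let $p$ be any prime.
\begin{enumerate}
\item For each $h\geq 2$ there is $c>0$ such that, for all but $O(X/\log X)$ of the degrees $d\leq X$ congruent to $-h$ modulo $q$, members of $v_h$-periodic families span a subgroup of rank at least $c(\log d)^{h-1}$ in the Adams--Novikov group $E_\infty^{h,d+h}$.
\item For each $A>0$, all but $O(X/\log X)$ of the degrees $d\leq X$ satisfy
\[\rank\ker\big(\pi_d\Sph_{(p)}\to\pi_d\TMF_{(p)}\big)\geq(\log d)^A.\]
\end{enumerate}
\end{theoremalph}

The exponent $h-1$ is best possible, by Theorem \ref{thm:upper}.

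These results have some limitations. The constants depend on the Hopkins--Smith theorem, and we do not compute them. Our families have unbounded periods, so they add to the $192$-periodic families of \cite{CD} and do not recover them. For $h\geq 3$ we prove nonvanishing by counting, and we do not show that any prescribed element is nonzero.

\subsection{Naming the periodic families}
All of our elements are Greek letter elements in the sense of \cite{MRW}, so the point is to realise enough generalised Moore spectra. Call a sequence $J=(j_1,\dots,j_h)$ of positive integers \emph{$C$-admissible} if $m$ divides $j_1$ and each $j_{r+1}$ is divisible by a power of $p$ which is at least $Cj_r$.

\begin{theoremalph}\label{thm:C}
For each prime $p$ and each $h\geq 2$ there is a constant $C\geq 1$ such that, for every $C$-admissible sequence $J$, there are finite spectra and self maps
\[Z_0=\Sph/p,\qquad f_r\colon\Sigma^{j_r|v_r|}Z_{r-1}\to Z_{r-1},\qquad Z_r=Z_{r-1}/f_r\qquad(1\leq r\leq h),\]
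where $f_r$ is a $v_r^{j_r}$-self map.
\end{theoremalph}

We fix such a realisation of each $J$. We write $g_J\in\pi_\ast\Sph$ for the composite of the inclusion of the bottom cell of $Z_{h-1}$, the map $f_h$, and the projection to the top cell.

\subsection{Consequences for exotic spheres}
Let $\Theta_d$ be the group of homotopy $d$-spheres, and $\Theta_d^{\mathrm{bp}}$ the subgroup of those bounding parallelisable manifolds. Spheres outside this subgroup are called \emph{very exotic}. For $d\geq 5$, Kervaire--Milnor \cite{KM} embed $\Theta_d/\Theta_d^{\mathrm{bp}}$ with index at most $2$ in the quotient of $\pi_d\Sph$ by the image of the $J$-homomorphism, which is cyclic. The $2$-ranks of $\pi_d\Sph$ and $\Theta_d/\Theta_d^{\mathrm{bp}}$ therefore differ by at most $2$, and Theorem \ref{thm:B} gives the following.

\begin{coralph}\label{cor:D}
There are very exotic spheres in all but $O(X/\log X)$ of the dimensions $d\leq X$. More precisely, for each $A>0$, the group $\Theta_d/\Theta_d^{\mathrm{bp}}$ has $2$-rank at least $(\log d)^A$ for all but $O(X/\log X)$ of the dimensions $d\leq X$.
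\end{coralph}

Wang--Xu \cite{WX} conjecture that above dimension $4$ only $S^5$, $S^6$, $S^{12}$, $S^{56}$ and $S^{61}$ have a unique smooth structure, and they settle the last odd dimension. In even dimensions, the lists in \cite{BMQ} and \cite{CD} together cover $58$ of the $96$ even classes modulo $192$. Corollary \ref{cor:D} proves the conjecture outside a set of dimensions of density zero.

\subsection{Related work}

\begin{remark}
For fixed $i$ and $j$, the existence of $\beta_{sn/j,i}$ for \emph{some} $n$ follows from \cite{HS,MRW}. The families $\beta_{32s/8}$ are pointed out in \cite[\S1]{BMQ}. What is new in Theorem \ref{thm:A} is that $n$ can be taken linear in $j$, and this is what gives part (2). At primes $p\geq 5$, Oka \cite{oka} constructed $\beta_{sp^a/j}$ for $j$ up to a constant multiple of $2^a$, by doubling $j$ with each $p$th power; see also Lin \cite{lin}. We claim no novelty for height two at those primes.
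\end{remark}

\begin{remark}
Burklund \cite{big} proves the upper bound $\exp(O(\log^3 d))$ for the $p$-rank of $\pi_d\Sph$ and conjectures that it is essentially sharp. He records that the constructions then known gave only a constant lower bound for the average rank. Burklund--Hahn--Levy--Schlank \cite[\S1]{BHLS} announce work with Carmeli and Yanovski which deduces from the failure of the telescope conjecture that the total rank of a fixed number of consecutive stems tends to infinity. That statement has no exceptional set, but it specifies neither a rate of growth nor individual degrees. Theorem \ref{thm:B} does not use it.
\end{remark}

\begin{remark}
Several ideas in the proof are borrowed. The obstruction theory in \S\ref{ssec:rees} is adapted from Burklund's construction of $\E_n$-structures on Moore spectra \cite{moore}, which builds on \cite{syn,PP}. Exponents of nilpotence are studied by Mathew \cite{mathew}, and Lemma \ref{lm:seed} is a version of an argument of Devinatz \cite{devinatz}. The comparison of Fox--Neuwirth cells \cite{FN} with a bar complex is classical; see \cite{ETW} for a general form. Proposition \ref{pr:lift} was suggested by the James--Hopf fibrations used by Devinatz--Hopkins--Smith \cite{DHS}.
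\end{remark}

\subsection{Proof of the main theorems}
There are two steps, construction and detection.

The usual way to build a self map is to raise a class $x$ to a power and use the Leibniz rule to lift it through a square-zero extension. Doubling the length of a complex in this way multiplies the period by the $p$-exponent of a ring spectrum, which is greater than $2$, so the resulting bounds are not linear. We do all of the lifting at once. In a filtered $\E_2$-ring, we show that $x^{p^ik}$ lifts through $k$ stages modulo $p^i$ whenever $k$ is a power of $p$. The reason is that the universal example contains a piece, defined by configurations in a half-plane, which is just a Moore spectrum. Applying this in a synthetic category also controls the cofibre of the resulting self map, and that allows an induction on the height.

At height two, detection is a consequence of the known $1$-line of the Adams--Novikov spectral sequence (ANSS). At height $h$, we show that a typical degree contains about $(\log d)^{h-1}$ of the elements $g_J$. Any relation among them comes from a lower line of the $E_2$-page for $\Sph/p$. A Frobenius descent argument shows that these lines have average dimension only $O((\log d)^{h-2})$.

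\subsection*{Outline}
In \S\ref{sec:gen} we define periodic families and set up a way to turn homotopy classes into self maps. In \S\ref{sec:syn} we prove the lifting result (Proposition \ref{pr:lift}) and the linear periodicity theorem (Theorem \ref{thm:linear}), and deduce Theorem \ref{thm:C}. In \S\ref{sec:upper} we bound the lines of the ANSS (Theorem \ref{thm:upper}). In \S\ref{sec:detect} we prove Theorems \ref{thm:A} and \ref{thm:B} and list some questions.

\subsection*{Notation and terminology}
From now on everything is $p$-local. A \emph{tensor category} is a $p$-local presentably symmetric monoidal stable $\infty$-category, with unit $\one$. The rank of a finite abelian $p$-group is its minimal number of generators. It does not increase on passing to subquotients, and it is subadditive in extensions.

We write $\fp_h=(p,v_1,\dots,v_{h-1})\subseteq\BP_\ast$, and $H^{s,t}(K)=\Ext^{s,t}_{\BP_\ast\BP}(\BP_\ast,K)$ for a comodule $K$. A \emph{$v_h^n$-self map} is a self map inducing multiplication by $v_h^n$ in $K(h)$-homology and zero in the other Morava $K$-theories. From \cite[Ths.7 and 9]{HS} we use the thick subcategory theorem, and the fact that a finite spectrum of type $h\geq 1$ has a $v_h^n$-self map for some power $n$ of $p$.

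\section{Generalities on periodic families}\label{sec:gen}
We use the notion of periodic family from \cite[\S3]{BHHM2} and \cite[\S2]{CD}.

\begin{mydef}
Let $f$ be a $v_h^n$-self map of a finite spectrum $Z$ of type $h$. Let $\iota\in\pi_\ast Z$ be a class killed by no power of $f$, and let $\partial$ be a map from $Z$ to a sphere. The sequence $\partial f^s\iota\in\pi_\ast\Sph$, for $s\geq 1$, is a \emph{$v_h^n$-periodic family}. It is \emph{nonzero} if all of its members are nonzero.
\end{mydef}

\subsection{From homotopy classes to self maps}
Let $\cC$ be a tensor category. A map $I\to\one$ \emph{kills} an object $Z$ if $I\otimes Z\to Z$ is null. Equivalently, $Z\to\one/I\otimes Z$ is a split monomorphism. This property passes to retracts of $Z$ and to all objects $Z\otimes Z'$. Write $I^k=I^{\otimes k}$, with tower maps $I^k\otimes I\to I^k$. If $I^k$ kills $Z'$ and $I^l$ kills $Z''$, then $I^{k+l}$ kills any extension $Z'\to Z\to Z''$, because $I^l\otimes Z\to Z$ lifts to $Z'$.

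Now let $V$ be an $\E_1$-algebra and $I=\fib(\one\to V)$. Then $I$ kills every $V$-module. Hence $I^k$ kills $\one/I^k$, which is filtered by the objects $I^j\otimes V$ for $j<k$. Similarly $p^{2i}$ kills $\one/p^i$. Put
\[U(i,k)=\one/p^i\otimes\one/I^k,\]
and say that $Z$ has \emph{level} $(i,k)$ if it is killed by $p^i$ and by $I^k$. In that case $Z\to U(i,k)\otimes Z$ is a split monomorphism.

\begin{mydef}
Let $\eta_B\colon\one\to B$ be a pointed object. A map $z\colon L\to B$ \emph{acts on $Z$ by} $g\colon L\otimes Z\to Z$ if $z\otimes Z\simeq(\eta_B\otimes Z)\circ g$.
\end{mydef}

The following facts are immediate. The map $g$ is unique if $\eta_B\otimes Z$ is a split monomorphism. If $z$ acts by $g$, then so does its image under any pointed map, and $z$ acts on $Z\otimes Z'$ by $g\otimes Z'$. If $z$ and $z'$ act on $Z$ by $g$ and $g'$, then $z\otimes z'$ acts by $gg'$.

\begin{lemma}\label{lm:act}
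\leavevmode
\begin{enumerate}
\item Given $y\colon L\to\one/I^3$, its image in $\one/I^2$ acts by a unique map $y_Z$ on each $Z$ killed by $I$.
\item Given $y\colon L\to U(2i,2k)$, its image in $U(i,k)$ acts by a unique map $y_Z$ on each $Z$ of level $(i,k)$.
\end{enumerate}
In both cases, the maps $y_Z$ commute with all maps between such objects, and $y_Z\otimes Z'\simeq y_{Z\otimes Z'}\simeq Z\otimes y_{Z'}$ for two such objects. In particular their cofibres satisfy $(Z/y)\otimes Z'\simeq Z\otimes(Z'/y)$.
\end{lemma}

\begin{proof}
If $I^k$ kills $Z$, then $I^{l+k}\otimes Z\to I^l\otimes Z$ is null. Hence $\one/I^{l+k}\otimes Z\to\one/I^l\otimes Z$ factors through the unit $Z\to\one/I^l\otimes Z$. The same holds with $p$ in place of $I$, and this gives existence in both cases. Let $B$ be $\one/I^2$ or $U(i,k)$. Uniqueness holds since $\eta_B\otimes Z$ is split. For $\varphi\colon Z\to Z'$, both $\varphi y_Z$ and $y_{Z'}\varphi$ become $y\otimes\varphi$ after composing with $\eta_B\otimes Z'$, so they agree. Finally $y_{Z\otimes Z'}\simeq y_Z\otimes Z'$ by uniqueness, and the other formula follows by taking $\varphi$ to be the swap.
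\end{proof}

\subsection{A sequence of finite rings}

\begin{lemma}\label{lm:seed}
Let $V$ be a finite $\E_1$-ring spectrum of type $h\geq1$, and $I=\fib(\Sph\to V)$. There are a power $e\geq p$ of $p$ and a class $x\in\pi_{e|v_h|}(\Sph/I^2)$ which acts on $V$ by a $v_h^e$-self map $v$, such that $v\otimes V/v$ and $x\otimes V/v$ are null.
\end{lemma}

\begin{proof}
The spectrum $\Sph/I^3$ has type $h$, so it has a $v_h^{e_0}$-self map with $e_0$ a power of $p$. Apply this map to the unit, and let $x_0$ be the image in $\pi_\ast(\Sph/I^2)$. By Lemma \ref{lm:act}(1), $x_0$ acts on $V$ by a map $v_0$. The Hurewicz images of $x_0$ show that $v_0$ is a $v_h^{e_0}$-self map. As $I^2$ kills $\Sph/I^2$, there is a pointed map $(\Sph/I^2)^{\otimes p}\to\Sph/I^2$. Let $x$ be the image of $x_0^{\otimes p}$. It acts on $V$ by $v=v_0^p$.

Let $Y=V\otimes V$ and $\psi=V\otimes v_0$. By Lemma \ref{lm:act}, $\psi$ is central in $[Y,Y]_\ast$ and is homotopic to $v_0\otimes V$. Use this homotopy to turn the commutative square formed by $v_0\otimes V$ and $V\otimes v_0$ into a square with all four sides $\psi$. Its homotopy differs from the constant homotopy by some $\theta\in[Y,Y]_\ast$. Pasting a $p\times p$ grid of these squares gives a square with all sides $\psi^p$, which induces $v\otimes V/v$ on the cofibre $Y/\psi^p=V\otimes V/v$. Its homotopy differs from the constant one by a sum of terms $\pm\psi^a\theta\psi^b$ with $a+b=2p-2\geq p$. By centrality, this sum has the form $\psi^p\theta'$. The constant homotopy induces zero on cofibres. So, suppressing suspensions, $v\otimes V/v$ is the composite
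\[Y/\psi^p\to Y\xrightarrow{\psi^p\theta'}Y\to Y/\psi^p,\]
which is null.

The map $v$ is left multiplication by the image of $x$ in $\pi_\ast V$. Thus $V/v$ is a right $V$-module, and so a retract of $V\otimes V/v$. The map $x\otimes V\otimes V/v$ factors through $v\otimes V/v$. Hence it is null, and so is its retract $x\otimes V/v$.
\end{proof}

\begin{mydef}\label{df:ell}
Put $V_1=\End(\Sph/p)$. Given $V_h$, choose $x$ and $v$ as in Lemma \ref{lm:seed} and put $V_{h+1}=\End(V_h/v)$. Thus $V_h$ is a finite $\E_1$-ring of type $h$. For a finite spectrum $Z$ of type at least $h$, let $\ell_h(Z)$ be the least $k$ such that $\fib(\Sph\to V_h)^k$ kills $Z$.
\end{mydef}

The number $\ell_h(Z)$ is subadditive in cofibre sequences, and it is finite by the thick subcategory theorem.

\section{Tools from filtered and synthetic spectra}\label{sec:syn}
The goal of this section is the following theorem.

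\begin{theorem}[Linear periodicity]\label{thm:linear}
For all $h,i\geq 1$ there is a power $C$ of $p$ with the following property. Let $Z$ be a finite spectrum of type $h$ killed by $p^i$, let $k\geq\ell_h(Z)$ be a power of $p$, and let $n$ be a positive multiple of $Ck$. Then $Z$ has a $v_h^n$-self map $f$ with $\ell_{h+1}(Z/f)\leq n$.
\end{theorem}

\subsection{Lifting powers in filtered $\E_2$-rings}
A \emph{filtered object} is a diagram $\cdots\to R^2\to R^1\to R^0$. Filtered objects carry the Day convolution, for which $R\mapsto R^0/R^1$ is symmetric monoidal. Let $B_N$ be the space of unordered configurations of $N$ points in $\mathbf{C}$. For an object $X$, the permutation action makes $X^{\otimes N}$ a local system on $B_N$. Its colimit $D_N(X)$ is the $N$th summand of the free $\E_2$-algebra on $X$. Call $L$ \emph{untwisted} if the local system $L^{\otimes N}$ on $B_N$ is constant for every $N$.

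\begin{prop}\label{pr:lift}
Let $R$ be a filtered $\E_2$-algebra in a tensor category, and let $x\colon L\to R^0/R^1$ be a map with $L$ untwisted. Let $i\geq 1$, let $k$ be a power of $p$, and let $N$ be a positive multiple of $p^ik$. Then the reduction of $x^N$ modulo $p^i$ lifts to a map
\[L^{\otimes N}\to\one/p^i\otimes R^0/R^{k+1}.\]
\end{prop}

\begin{proof}
\emph{Reduction to spectra.} Let $T$ be the filtered spectrum with $T^1=\Sph$ and all other terms zero, and put $D=D_N(\Sigma^{-1}T)$. The map $x$ is the same as a filtered map $L\otimes\Sigma^{-1}T\to R$. As $L$ is untwisted, it induces a filtered map $L^{\otimes N}\otimes D\to R$. We have $D^0/D^1=\Sigma^\infty_+B_N$, and the restriction of $L^{\otimes N}\otimes D^0/D^1\to R^0/R^1$ to a point of $B_N$ is $x^N$. So it suffices to lift the class of a point to $\pi_0(\Sph/p^i\otimes D^0/D^{k+1})$.

\emph{A geometric model.} Let $A_k\subseteq\R^N$ be the closed set of vectors with no positive coordinate and at most $k$ negative coordinates. We claim that
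\begin{equation}\label{eq:model}
(T^{\otimes N})^0/(T^{\otimes N})^{k+1}\simeq\Sigma^\infty\big(\R^N/(\R^N\smallsetminus A_k)\big),
\end{equation}
equivariantly and compatibly as $k\geq 0$ varies, where quotients are homotopy cofibres. Let $O\subseteq\R^N$ be the open set where some coordinate is positive. For $S\subseteq\{1,\dots,N\}$, let $O_S$ be the open set where the coordinates in $S$ are negative. For $N=1$, the map $O_{\{1\}}/\varnothing\to\R/O$ is a model for $T^1\to T^0$. In general, the cube $S\mapsto O_S/(O_S\cap O)$ is the $N$th smash power of this map. The term $(T^{\otimes N})^w$ is the colimit of this cube over $|S|\geq w$. Since $O_S\cap O_{S'}=O_{S\cup S'}$, this colimit is the union of the sets $O_S$ with $|S|\geq w$, relative to its intersection with $O$. This proves \eqref{eq:model}.

Let $\rho$ be the real permutation bundle on $B_N$. By \eqref{eq:model}, $D^0/D^{k+1}$ is the Thom spectrum of $-\rho$ over the total space of $\rho$, relative to the complement of the fibrewise subset $A_k$. Taking real parts of the points of a configuration defines a section of $\rho$. The preimage of $A_k$ is the closed set $Y_k\subseteq B_N$ of configurations in the closed left half-plane with at most $k$ points off the imaginary axis. Let $\Psi_k$ be the Thom spectrum of $-\rho$ over the pair $(B_N,B_N\smallsetminus Y_k)$. It is finite, as the pair is semialgebraic. The section gives a commutative square
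\[\begin{array}{ccc}
\Psi_k&\longrightarrow&D^0/D^{k+1}\\
\downarrow&&\downarrow\\
\Psi_0&\longrightarrow&D^0/D^1.
\end{array}\]
The section is transverse to zero and its zero locus $Y_0$ is contractible. Hence $\Psi_0\simeq\Sph$, and the lower map is the class of a point.

\emph{The cohomology of $\Psi_k$.} The space $B_N$ is an oriented $2N$-manifold. The Thom isomorphism and Poincar\'e duality therefore identify $H^{-r}(\Psi_k;\Z)$ with the Borel--Moore homology $H^{\mathrm{BM}}_{N+r}(Y_k;\Z^{\mathrm{sgn}})$.

Decompose $Y_k$ into Fox--Neuwirth cells. The cell $(a_1,\dots,a_r;a)$ consists of the configurations with $a$ points on the axis and with $a_1,\dots,a_r\geq 1$ points, from left to right, on $r$ other vertical lines. Here $a\geq N-k$ and $a+\sum a_l=N$, and the cell has dimension $N+r$. Use the lexicographic order of the points to orient the cell and to trivialise the sign system on it. A face is obtained by merging two adjacent lines, one of which may be the axis. If these carry $b$ and $b'$ points, the face is covered once for each $(b,b')$-shuffle. The sign of the shuffle occurs once in the orientation and once in the coefficients, so it cancels. The $l$th face thus has coefficient $(-1)^l\binom{b+b'}{b}$, up to a sign depending only on $r$ and $N$.

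Let $\Gamma$ be the divided power algebra over $\Z$, with basis $\gamma_b$ of weight $b$. We have shown that the cellular chain complex is the weight $N$ part of the normalised bar complex $B(\Z,\Gamma,\Gamma_{\geq N-k})$. Hence
\[H^{-r}(\Psi_k;\Z)\cong\Tor_r^\Gamma(\Z,\Gamma_{\geq N-k})_N.\]
For $r=0$, this is generated by the class $\gamma_N$ of the cell $Y_0$, with relations $\binom Nb\gamma_N=0$ for $1\leq b\leq k$. Since $\binom Nb=\frac Nb\binom{N-1}{b-1}$, it is $p$-locally $\Z/p^{i'}$ for some $i'\geq i$.

By Lucas' theorem, $\Gamma/p=\Gamma'\otimes\Gamma''$ as algebras, where $\Gamma'$ is spanned by the $\gamma_b$ with $b<k$ and $\Gamma''$ by the $\gamma_b$ with $k\mid b$. As $k$ divides $N$, we also have $\Gamma_{\geq N-k}/p=\Gamma'\otimes\Gamma''_{\geq N-k}$. Therefore
\[H^{-\ast}(\Psi_k;\F_p)\cong\Tor_\ast^{\Gamma''}(\F_p,\Gamma''_{\geq N-k})_N.\]
The bar complex for the right side has just two basis elements, $\gamma_N$ and $[\gamma_k]\gamma_{N-k}$. The group $\Z/p^{i'}$ already accounts for two dimensions of mod $p$ cohomology, so $\Psi_k$ has no other $p$-local cohomology.

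\emph{Conclusion.} It follows that the Spanier--Whitehead dual of $\Psi_k\to\Psi_0$ is the inclusion of the bottom cell $\Sph\to\Sph/p^{i'}$. The unit $\Sph\to\Sph/p^i$ extends along it. The adjoint of an extension is a class in $\pi_0(\Sph/p^i\otimes\Psi_k)$ lifting the unit of $\Sph/p^i\otimes\Psi_0$. Its image in $\Sph/p^i\otimes D^0/D^{k+1}$ is the required lift.
\end{proof}

\subsection{A synthetic Rees algebra}\label{ssec:rees}
We want to apply Proposition \ref{pr:lift} to an Adams tower $I^\bullet$, but this tower is not given as a filtered $\E_2$-ring. It will be enough to find a filtered $\E_2$-ring which maps to it.

Let $\cP$ be the $\infty$-category of additive presheaves of spectra on the $\infty$-category of finite spectra. We use the following standard facts; see \cite[\S2]{syn} and \cite[\S4.8.1]{HA}. It is a tensor category, generated by the objects $\nu Y=\tau_{\geq0}\map(-,Y)$. The functor $\nu$ is additive and symmetric monoidal, and $\map(\nu Y,\nu Y')=\tau_{\geq0}\map(Y,Y')$. There is a symmetric monoidal left adjoint $\tau^{-1}\colon\cP\to\Sp$ with $\tau^{-1}\nu Y=Y$.

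\begin{mydef}
Let $V$ be a finite $\E_1$-ring, and put $\tI_V=\fib(\one\to\nu V)$. A finite spectrum $E$ is \emph{$V$-injective} if it is killed by $\fib(\Sph\to V)$. An object $X$ of $\cP$ has
\begin{itemize}
\item \emph{$V$-depth $\geq a$} if $\map(X,\nu E)$ is $a$-connective for every $V$-injective $E$;
\item \emph{$V$-length $\leq a$} if it is a finite iterated extension of objects $\Sigma^{-j}\nu E$ with $j<a$ and $E$ being $V$-injective.
\end{itemize}
\end{mydef}

Both conditions are closed under extensions, and suspension lowers both bounds by one. The unit has depth $\geq0$.

\begin{lemma}\label{lm:depth}
Depth and length with respect to $V$ have the following properties.
\begin{enumerate}
\item Every map from an object of depth $\geq a$ to one of length $\leq a$ is null.
\item Tensoring with $\nu Y$ preserves both bounds.
\item For any finite $\E_1$-ring $V'$, tensoring with $\tI_{V'}$ preserves the bound on depth and raises the bound on length by at most one.
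\item Tensoring with $\tI_V$ raises the bound on depth by one.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate. Part (2) holds because $\nu Y$ is dual to $\nu(DY)$, and both $Y\otimes E$ and $DY\otimes E$ are injective if $E$ is. Part (3) follows from the cofibre sequence $\Sigma^{-1}\nu V'\to\tI_{V'}\to\one$. For (4), let $E$ be injective. Then $E$ is a retract of the module $V\otimes E$, so $DV\otimes E\to E$ is a split epimorphism. Its fibre $E'$ is injective. As $\nu$ is additive, we get $\map(\tI_V\otimes X,\nu E)\simeq\Sigma\map(X,\nu E')$.
\end{proof}

\begin{prop}\label{pr:rees}
Let $V$ be a finite $\E_1$-ring, $I=\fib(\Sph\to V)$ and $\tI=\tI_V$. There is a filtered $\E_2$-algebra $R$ in $\cP$ with $R^0=\one$, together with a pointed map $\nu(\Sph/I^2)\to R^0/R^1$ and a map of towers of pointed objects $R^0/R^\bullet\to\one/\tI^\bullet$.
\end{prop}

\begin{proof}
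Let $F$ be the filtered object $\cdots\to0\to\tI^2\to\one$. It is pointed by the filtered unit $\cdots\to0\to0\to\one$, with cofibre $\tI^2\otimes T$, where $T$ is as in the proof of Proposition \ref{pr:lift}. Let $R$ be the free $\E_2$-algebra on the pointed object $F$. The pointing gives $F$ a two-step increasing filtration, and free algebras commute with passage to the associated graded. Hence $R$ has an exhaustive increasing filtration with quotients $D_r(\tI^2\otimes T)$ for $r\geq0$.

Let $r\geq1$. The spectrum $(T^{\otimes r})^w$ vanishes unless $1\leq w\leq r$, so $R^0=\one$. In that range it is a finite complex of dimension at most $r-w$. Indeed, it is a colimit of copies of $\Sph$ and $0$ over the poset of subsets of $\{1,\dots,r\}$ of size at least $w$. Also, $B_r$ is equivalent to a finite complex of dimension $r-1$. So $D_r(\tI^2\otimes T)^w$ is a finite extension of objects $\Sigma^a\tI^{2r}$ with $a\leq 2r-w-1$. By Lemma \ref{lm:depth}(4), it has depth $\geq w+1$. A sequential limit of $(w+1)$-connective spectra is $w$-connective, so $R^w$ has depth $\geq w$.

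The cofibre $\tI^w\otimes\nu V$ of $\tI^{w+1}\to\tI^w$ has length $\leq w+1$. So any map $R^{w+1}\to\tI^w$ lifts to $\tI^{w+1}$. By induction, the identity of $\one$ extends to a map of towers $R^\bullet\to\tI^\bullet$, and we take cofibres.

The map $F\to R$ gives a pointed map $\one/\tI^2\to R^0/R^1$. It remains to find a pointed map $\nu(\Sph/I^2)\to\one/\tI^2$. The object $X=\one/\tI^2$ is a finite extension of objects $\Sigma^{-j}\nu Y'$ with $j\geq0$. Hence the cofibre of $\map(\nu Y,X)\to\map(Y,\tau^{-1}X)$ has homotopy only in negative degrees, and $[\nu Y,X]\cong[Y,\Sph/I^2]$ for all finite $Y$. Take the map corresponding to the identity of $Y=\Sph/I^2$. It is pointed, by the case $Y=\Sph$.
\end{proof}

\begin{lemma}\label{lm:untwisted}
Let $d$ be even and $L=\Sigma^{-1}\nu(\Sph^{d+1})$. Then $L^{\otimes p}$ is untwisted.
\end{lemma}

\begin{proof}
As $L$ is invertible, the local system $L^{\otimes N}$ is classified by an element $\lambda$ of the abelian group $[B_N,B\Aut(\one)]$. The bundle $\rho\otimes\mathbf{C}$ is trivialised by the Vandermonde sections $(z_1^j,\dots,z_N^j)$ for $0\leq j<N$. So even spheres are untwisted, and $2\lambda=0$. This settles $p=2$. The permutation signs of the two odd spheres in $L$ cancel, so $\lambda$ lifts to the simply connected cover of $B\Aut(\one)$. The homotopy groups of this cover are the positive $p$-local stable stems. So $\lambda$ has $p$-power order, and it vanishes if $p$ is odd.
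\end{proof}

\subsection{Self maps with linear periods}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $V=V_h$ and $M=V_{h+1}$. Let $x$ and $v$ be as in Definition \ref{df:ell}, of degree $d=e|v_h|$. Then $V/v$ is $M$-injective, and $x\otimes M$ and $v\otimes M$ are null. Increase $i$ so that $p^i$ kills $V$, and put $C=ep^{8i+3}$. Thus $n=epN$, where $N$ is a multiple of $p^{8i}\cdot p^2k$.

\emph{A localisation.} Consider the cofibre sequences $Y'\to Y\to Y''$ of finite spectra which split after tensoring with $M$. Let $\cD$ be the quotient of $\cP$ by the localising subcategory generated by the cofibres of the maps $\nu Y/\nu Y'\to\nu Y''$. This subcategory is a tensor ideal killed by $\tau^{-1}$. So $\cD$ is a tensor category and $\tau^{-1}$ factors through it. If $E$ is $M$-injective, then $\map(-,E)$ takes each of these sequences to a short exact sequence on homotopy groups, so $\nu E$ is local. Consequently the unit of $\cD$ has $M$-depth $\geq0$, and Lemma \ref{lm:depth} holds in $\cD$ for $M$-depth and $M$-length, with the same proof. We now work in $\cD$, and write $\widetilde U(a,b)=\one/p^a\otimes\one/\tI_V^b$.

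\emph{The synthetic self map.} The sequences
\[V\to V/v\to\Sigma^{d+1}V,\qquad\Sph/I^2\to\mathrm{cofib}(x)\to\Sph^{d+1}\]
split after tensoring with $M$, so $\nu$ takes them to cofibre sequences in $\cD$. With $L=\Sigma^{-1}\nu(\Sph^{d+1})$, their boundary maps are lifts
\[\tilde v\colon L\otimes\nu V\to\nu V,\qquad\tilde x\colon L\to\nu(\Sph/I^2)\]
of $v$ and $x$, and the cofibre of $\tilde v$ is $\nu(V/v)$. Since $x$ acts on $V$ by $v$, the first sequence maps to the tensor product of the second with $V$, by the unit on the left and the identity on the right. Hence $\tilde x$ acts on $\nu V$ by $\tilde v$.

Let $R$ be the image in $\cD$ of the algebra in Proposition \ref{pr:rees}. By Lemma \ref{lm:untwisted}, Proposition \ref{pr:lift} applies to the $p$th power of the image of $\tilde x$ in $R^0/R^1$. It gives a map
\[y\colon L^{\otimes pN}\to\one/p^{8i}\otimes R^0/R^{p^2k+1}\to\widetilde U(8i,4k).\]
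By Lemma \ref{lm:act}(2), $y$ defines a self map of each object of level $(4i,2k)$. Two such objects are $\nu V$ and $\widetilde W=\widetilde U(2i,2k)$. The image of $y$ in $\widetilde U(4i,1)$ is the image of $\tilde x^{\otimes pN}$ under a pointed map, so it acts on $\nu V$ by $\tilde v^{pN}$. This action is unique, because $\nu V$ has level $(4i,1)$. Therefore $y_{\nu V}=\tilde v^{pN}$, and
\begin{equation}\label{eq:swap}
(\widetilde W/y)\otimes\nu V\simeq\widetilde W\otimes(\nu V/\tilde v^{pN}).
\end{equation}

\emph{The cofibre.} Put $X=(\widetilde W/y)\otimes\widetilde W$. The object $\nu V/\tilde v^{pN}$ is an extension of the objects $L^{\otimes l}\otimes\nu(V/v)$ for $l<pN$, so it has $M$-length $\leq pN$. The object $\widetilde W$ is an extension of objects $\Sigma^\varepsilon\tI_V^j\otimes\nu V$ with $\varepsilon\in\{0,1\}$ and $j<2k$. Apply this to the last factor of $X$, then use \eqref{eq:swap}, and then apply it to the remaining factor $\widetilde W$. Lemma \ref{lm:depth} shows that $X$ has $M$-length $\leq pN+4k$. The same description of $\widetilde W$ shows that $\widetilde W$ and $\widetilde W/y$ have $M$-depth $\geq-1$, and that $X$ has $M$-depth $\geq-2$. By parts (1) and (4) of Lemma \ref{lm:depth}, $X$ is killed by $\tI_M^{pN+4k+2}$.

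\emph{Return to spectra.} Apply $\tau^{-1}$. We obtain a class $y\in\pi_\ast U(8i,4k)$ with $y_V=v^{pN}$ such that, for $W=U(2i,2k)$,
\[\ell_{h+1}\big((W/y)\otimes W\big)\leq pN+4k+2\leq n.\]
The spectrum $Z$ has level $(i,k)$, so we can put $f=y_Z$. We have $f\otimes V\simeq Z\otimes v^{pN}$, so $f$ is a $v_h^n$-self map by the K\"unneth theorem. The cofibre $Z/f$ has level $(2i,2k)$. It is therefore a retract of
\[(Z/f)\otimes W\otimes W\simeq Z\otimes(W/y)\otimes W,\]
and $\ell_{h+1}(Z/f)\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $f_1$ be the $(j_1/m)$th iterate of Adams' self map of $\Sph/p$. By subadditivity, $\ell_2(Z_1)\leq aj_1$ for a constant $a\geq1$. Suppose that $2\leq r\leq h$ and that $Z_{r-1}$ has been constructed with $\ell_r(Z_{r-1})\leq aj_{r-1}$. It is killed by $p^{2^r}$, since it is built from $2^{r-1}$ copies of $\Sph/p$. Choose a power $k$ of $p$ with $aj_{r-1}\leq k\leq paj_{r-1}$. Let $C(r)$ be the constant in Theorem \ref{thm:linear} for height $r$ and $i=2^r$. If $C\geq paC(r)$, then admissibility implies that $C(r)k$ divides $j_r$. So $f_r$ exists, with $\ell_{r+1}(Z_r)\leq j_r$, and the induction continues.
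\end{proof}

\section{On the size of the Adams--Novikov $E_2$-page}\label{sec:upper}
For a nonnegatively graded $\F_p$-vector space $H$, write $\|H\|_X$ for its total dimension in degrees at most $X$. Cohomology groups are graded by internal degree.

\begin{theorem}\label{thm:upper}
For each $s\geq0$, we have
\[\|H^s(\BP_\ast/p)\|_X=O(X\log^sX),\qquad\sum_{0<t\leq X}\rank H^{s+1,t}(\BP_\ast)=O(X\log^sX).\]
\end{theorem}

We prove this on the associated graded. Let $P=\F_p[t_1,t_2,\dots]$ be the Hopf algebra with $\Delta t_a=\sum_bt_b\otimes t_{a-b}^{p^b}$, where $t_0=1$. For $n\geq1$, let
\[Q_n=\F_p[q_n,q_{n+1},\dots],\qquad q_a\mapsto\sum_{b=n}^aq_b\otimes t_{a-b}^{p^b}.\]
Here $|t_a|=|q_a|=2(p^a-1)$. Let $P_r\subseteq P$ be the Hopf subalgebra of $p^r$th powers. Then $Q_n$ is a $P_r$-comodule algebra for $r\leq n$.

The quotient $K_r=P_r/\!\!/P_{r+1}$ is the truncated polynomial algebra of height $p$ on the primitive classes $t_a^{p^r}$. There is a Cartan--Eilenberg spectral sequence \cite[A1.3.14]{green}
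\begin{equation}\label{eq:CE}
H^a\big(P_{r+1};H^b(K_r;Q_n)\big)\Longrightarrow H^{a+b}(P_r;Q_n).
\end{equation}

\begin{lemma}\label{lm:frob}
We have $H^0(K_n;Q_n)=\F_p[q_n,q_{n+1}^p,q_{n+2}^p,\dots]$. For $b>0$, the group $H^b(K_n;Q_n)$ is killed by $q_n^{p-1}$.
\end{lemma}

\begin{proof}
Write $x=q_n$. The $K_n$-coaction is $q_{n+a}\mapsto q_{n+a}\otimes1+x\otimes t_a^{p^n}$ for $a\geq1$. Dually, it is given by the commuting derivations $\delta_a=x\,\partial/\partial q_{n+a}$, which satisfy $\delta_a^p=0$. This gives $H^0$.

Let $T_a$ be the free $\F_p[x]$-module on $1,q_{n+a},\dots,q_{n+a}^{p-1}$. The cohomology is computed by the tensor product over $\F_p[x]$ of $H^0(K_n;Q_n)$ and the complexes
\[T_a\xrightarrow{\delta_a}T_a\xrightarrow{\delta_a^{p-1}}T_a\xrightarrow{\delta_a}\cdots\qquad(a\geq1).\]
Only finitely many factors matter in each internal degree. Each of these complexes is a direct sum of $\F_p[x]$ in cohomological degree $0$ and of two-term complexes $\F_p[x]\to\F_p[x]$ with differential $x$ or $x^{p-1}$. Multiplication by $x^{p-1}$ is nullhomotopic on any tensor product with a two-term factor.
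\end{proof}

\begin{prop}\label{pr:graded}
For $n\geq1$, $0\leq r\leq n$ and $s\geq0$, we have $\|H^s(P_r;Q_n)\|_X=O(X\log^sX)$.
\end{prop}

\begin{proof}
We use induction on $s$, for all $n$ and $r$ at once. All the groups are finite in each degree.

First let $r=n$. Put $x=q_n$, $\cH=H^s(P_n;Q_n)$ and $g(X)=\|\cH\|_X$. By Lemma \ref{lm:frob}, $H^0(K_n;Q_n)$ is the direct sum of $p$ shifted copies of the comodule of $p$th powers in $Q_n$. Frobenius identifies the $P_{n+1}$-cohomology of this comodule with $\cH$, with degrees multiplied by $p$. So the image $\cH'\subseteq\cH$ of the edge map in \eqref{eq:CE} satisfies $\|\cH'\|_X\leq p\,g(X/p)$. By Lemma \ref{lm:frob} again, $x^c\cH\subseteq\cH'$ for $c=s(p-1)$. With $\kappa=c|x|$, this gives
\[g(X)\leq\|\ker(x^c\colon\cH\to\cH)\|_X+p\,g\big((X+\kappa)/p\big).\]
If $s=0$, this reads $g(X)\leq p\,g(X/p)$, so $g(X)=O(X)$. Let $s\geq1$. As $Q_n/x=Q_{n+1}$, the kernel of $x$ on $\cH$ is a shifted quotient of $H^{s-1}(P_n;Q_{n+1})$. By induction, the first term on the right is $O(X\log^{s-1}X)$. For $X_l=p^l+\kappa/(p-1)$ we obtain
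\[p^{-l}g(X_l)\leq p^{-(l-1)}g(X_{l-1})+O(l^{s-1}).\]
Summing over $l$ gives $g(X_l)=O(p^ll^s)$, as required.

Now use descending induction on $r$. For $r<n$, the coaction of $K_r$ on $Q_n$ is trivial, so $H^b(K_r;Q_n)=H^b(K_r;\F_p)\otimes Q_n$. The algebra $H^\ast(K_r;\F_p)$ is generated in cohomological degrees $1$ and $2$, with $O(\log X)$ generators of internal degree at most $X$. Hence $\|H^b(K_r;\F_p)\|_X=O(\log^bX)$. The filtration of $H^b(K_r;\F_p)$ by internal degree has trivial comodules as quotients. So \eqref{eq:CE} gives
\[\|H^s(P_r;Q_n)\|_X\leq\sum_{a+b=s}\|H^b(K_r;\F_p)\|_X\cdot\|H^a(P_{r+1};Q_n)\|_X=O(X\log^sX).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Filter the cobar complex of $\BP_\ast/p$ by powers of $(v_1,v_2,\dots)$. This filtration is finite in each degree. It gives the algebraic Novikov spectral sequence $H^s(P;Q_1)\Rightarrow H^s(\BP_\ast/p)$; see \cite[\S4.4]{green}. So the first estimate follows from Proposition \ref{pr:graded}. For $t>0$, the group $H^{s+1,t}(\BP_\ast)$ is finite, and its subgroup killed by $p$ is a quotient of $H^{s,t}(\BP_\ast/p)$. This gives the second estimate.
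\end{proof}

\section{Detecting new periodic families in stable stems}\label{sec:detect}

\subsection{Greek letter elements}\label{ssec:greek}
We recall the construction in \cite[\S3]{MRW}; see also \cite[\S5.1]{green}. Put $\cN^0=\BP_\ast$ and $\cN^{r+1}=v_r^{-1}\cN^r/\cN^r$, where $v_0=p$. The connecting maps compose to a homomorphism
\[\Gk\colon H^{0,t}(\cN^h)\to H^{h,t}(\BP_\ast).\]

Suppose that $Z_0=\Sph/p^i$ and $Z_r=Z_{r-1}/f_r$, where $f_r$ is a $v_r^{j_r}$-self map. By induction, $\BP_\ast Z_r=\BP_\ast/(p^i,w_1,\dots,w_r)$ for an invariant regular sequence with $w_r\equiv v_r^{j_r}$ modulo $\fp_r$, up to a unit which we suppress. Indeed, $f_r$ induces multiplication by an invariant element $w_r$. This is not nilpotent, as the telescope of $f_r$ has nonzero $K(r)$-homology. The invariants of $\BP_\ast/\fp_r$ are $\F_p[v_r]$, which gives the congruence, and regularity follows from it.

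There is an embedding of comodules $\BP_\ast Z_{h-1}\to\cN^h$, sending $1$ to the fraction $1/(p^iw_1\cdots w_{h-1})$, and it is compatible with the connecting maps. The geometric boundary theorem \cite[Th.2.3.4]{green} says that, for a cofibre sequence which is short exact on $\BP$-homology, the connecting map on $E_2$-pages preserves permanent cycles and represents the boundary map on homotopy groups. So if $\alpha\in\pi_\ast Z_{h-1}$ has Hurewicz image $w$, then its projection to the top cell has filtration at least $h$. Up to sign, it is represented by the permanent cycle $\Gk(w/p^iw_1\cdots w_{h-1})$.

In particular, $g_J$ is represented by $\Gk(z_J)$, where $z_J=w_h/(p\,w_1\cdots w_{h-1})$. The internal degree of $z_J$ is $2(p-1)u(J)$, where
\[u(J)=e_hj_h-\sum_{r<h}e_rj_r,\qquad e_r=\frac{p^r-1}{p-1}.\]

\begin{lemma}\label{lm:indep}
Fractions $z_J$ with distinct $(j_1,\dots,j_{h-1})$ are linearly independent over $\F_p$ in $\cN^h$. In particular, this holds for distinct $J$ with the same value of $u(J)$.
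\end{lemma}

\begin{proof}
The congruences for the $w_r$ give, successively for $r<h$,
\[v_1^{j_1-1}\cdots v_{r-1}^{j_{r-1}-1}z_J=\frac{w_h}{p\,v_1\cdots v_{r-1}v_r^{j_r}w_{r+1}\cdots w_{h-1}}.\]
This element is killed by $v_r^{j_r}$. At the end we get $v_1^{j_1-1}\cdots v_{h-1}^{j_{h-1}-1}z_J=v_h^{j_h}/(p\,v_1\cdots v_{h-1})$, which is nonzero. Hence the lexicographically largest tuple of pole orders in the monomial expansion of $z_J$ is $(j_1,\dots,j_{h-1})$.
\end{proof}

\subsection{Counting admissible sequences}

\begin{prop}\label{pr:count}
Let $h\geq2$ and $C\geq1$. There are $c,\delta>0$ such that, for all but $O(X^{1-\delta})$ of the positive multiples $u\leq X$ of $m$, at least $c(\log X)^{h-1}$ sequences $J$ are $C$-admissible and satisfy $u(J)=u$.
\end{prop}

\begin{proof}
Choose a power $b\geq4e_hC$ of $p$. Let $L$ be maximal with $e_hb^{(h-1)L}\leq X$, so that $L$ is comparable to $\log X$. For $1\leq r<h$, put $\Lambda_r=\{(r-1)L+2,\dots,rL\}$. Put $\mu_r=1$ for $r<h-1$, and $\mu_{h-1}=e_h$.

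Given $u$ and elements $n_r\in\Lambda_r$, define $j_r\in[1,\mu_rb^{n_r}]$ successively by
\[u+e_1j_1+\dots+e_rj_r\equiv0\pmod{\mu_rb^{n_r}}.\]
This is possible since each $e_r$ is prime to $p$, and $e_{h-1}$ is prime to $e_h=pe_{h-1}+1$. Define the positive integer $j_h$ by $u(J)=u$. Then $m$ divides $j_1$, and $b^{n_r}$ divides $j_{r+1}$. Call $n_r$ \emph{good} for $(n_1,\dots,n_{r-1})$ if
\[b^{n_r-1}<j_r\leq b^{n_r}/C.\]
If every $n_r$ is good, then $J$ is $C$-admissible and determines $(n_1,\dots,n_{h-1})$.

Goodness depends only on $u$ modulo $e_hb^{(h-1)L}$. Choose $u$ uniformly among the multiples of $m$ modulo this number, and fix $n_1,\dots,n_{r-1}$. For $n_r\in\Lambda_r$, condition on the residue of $u$ modulo $e_hb^{n_r-1}$. This determines $j_1,\dots,j_{r-1}$, the goodness of all smaller elements of $\Lambda_r$, and the residue of $j_r$ modulo $\mu_rb^{n_r-1}$. The number $j_r$ is then uniformly distributed over the $b$ lifts of this residue. The second smallest lift lies in $(\mu_rb^{n_r-1},2\mu_rb^{n_r-1}]$, and so makes $n_r$ good.

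The number of good elements of $\Lambda_r$ therefore dominates a binomial variable with $L-1$ trials and success probability $1/b$. By the Chernoff bound, it is at least $(L-1)/2b$ except with probability at most $\exp(-(L-1)/8b)$. Take a union bound over the $O(L^{h-2})$ choices of $r$ and $(n_1,\dots,n_{r-1})$. Outside a proportion $O(X^{-\delta})$ of the residues $u$, there are then at least $((L-1)/2b)^{h-1}$ tuples in which every $n_r$ is good. The modulus is at most $X$, so this proves the claim.
\end{proof}

\subsection{The families of height two}
Let $p=2$. The computation of the $1$-line shows that $H^{0,t}(\cN^1)\to H^{0,t}(v_1^{-1}\cN^1)$ is surjective for $t>4$; see \cite[\S4]{MRW} or \cite[\S5.2]{green}. Also $H^{1,t}(\cN^1)\cong H^{2,t}(\BP_\ast)$. Hence
\begin{equation}\label{eq:inj}
\Gk\colon H^{0,t}(\cN^2)\to H^{2,t}(\BP_\ast)\quad\text{is injective for }t>4.
\end{equation}
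No differential hits the $2$-line in these degrees, since the $0$-line is concentrated in degree zero.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose a self map $\phi$ of $\Sph/2^i$ inducing $v_1^{m_i}$ in $\BP$-homology, with $m_i$ a power of two. For $i=1$ take Adams' map. In general, take the $2^{i-1}$th iterate of a Hopkins--Smith self map.

The $2$-completion of $\pi_\ast\tmf$ is a finitely generated $\Z_2$-algebra \cite[Ch.9]{BR}. So $\tmf_\ast(\Sph/2^i)$ is a Noetherian module. Hence there is an $a$, depending only on $i$, such that $\phi^a$ kills all of its $\phi$-power torsion.

Let $Z$ be the cofibre of $\phi^{a+j/m_i}$, with inclusion $\iota\colon\Sph/2^i\to Z$. Let $\partial_1$ be its projection to a suspension of $\Sph/2^i$, and let $\partial_0\colon\Sph/2^i\to\Sph^1$ be the pinch map. The spectrum $Z$ is killed by $2^{4i}$, and $\ell_2(Z)=O(j)$ by subadditivity. By Theorem \ref{thm:linear}, there is a $C_i$ such that $Z$ has a $v_2^n$-self map $f$ for every power of two $n\geq C_ij$. It induces multiplication by some $w\equiv v_2^n$ modulo $\fp_2$.

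Let $\theta_0\in\pi_0(\Sph/2^i)$ be the bottom cell. For $i=1$, let $\theta_1\in\pi_2(\Sph/2)$ be a lift of the Hopf map; its Hurewicz image is $v_1$. Define
\[\beta_{sn/j,i}=\partial_0\phi^a\partial_1f^s\iota\theta_0,\qquad\beta_{sn/j-1}=\partial_0\phi^a\partial_1f^s\iota\theta_1.\]
The classes $\partial_1f^s\iota\theta_\varepsilon$ are $\phi$-power torsion. By the choice of $a$, both families vanish in $\pi_\ast\tmf$, and so in $\pi_\ast\TMF$.

As in \S\ref{ssec:greek}, they are represented by $\Gk(w^s/2^iv_1^j)$ and $\Gk(w^s/2v_1^{j-1})$. These two fractions have orders $2^i$ and $2$, because $w^s\equiv v_2^{sn}$ modulo $\fp_2$. By \eqref{eq:inj}, their images on the $E_\infty$-page have the same orders. So both families are nonzero, of filtration $2$. The element $\beta_{sn/j,i}$ is killed by $2^i$, as it lies in the image of $\partial_0$. This proves (1).

For (2), write $d=2u-2$ or $d=2u$, where $4$ divides $u$. A $C_1$-admissible pair $(j_1,j_2)$ with $3j_2-j_1=u$ gives the member $\beta_{j_2/j_1,1}$ or $\beta_{j_2/j_1-1}$ in degree $d$. The corresponding fractions have distinct pole orders in $v_1$. So they are linearly independent, and they remain so on the $E_\infty$-page by \eqref{eq:inj}. Now apply Proposition \ref{pr:count} with $h=2$.
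\end{proof}

\subsection{Collecting the families of all heights}
Let $p$ be any prime, let $h\geq2$, and let $C$ be as in Theorem \ref{thm:C}. Write $S_t\subseteq H^{0,t}(\cN^h)$ for the $\F_p$-span of the classes $z_J$ of degree $t$ with $J$ being $C$-admissible. The map $\Gk$ takes $S_t$ to permanent cycles.

\begin{prop}\label{pr:kernel}
Let $\varepsilon(t)$ be the dimension of the kernel of $S_t\to E_\infty^{h,t}$. Then
\[\sum_{0<t\leq X}\varepsilon(t)=O(X\log^{h-2}X).\]
\end{prop}

\begin{proof}
An admissible sequence is nondecreasing, and $e_h>\sum_{r<h}e_r$. So $j_{h-1}\leq j_h\leq u(J)\leq X$ whenever $z_J$ has degree at most $X$. The proof of Theorem \ref{thm:C} then gives $\ell_h(Z_{h-1})=O(X)$. A fixed power of $\fp_h$ kills $\BP_\ast V_h$, and so kills the $\BP$-homology of every $V_h$-module. The spectrum $Z_{h-1}$ is a retract of an extension of $\ell_h(Z_{h-1})$ such modules. Hence there is a power $b=O(X)$ of $p$ such that $\fp_h^b$ kills $S_t$ for all $t\leq X$.

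For $0\leq r<h$, put $B_r=\BP_\ast/(p,v_1^b,\dots,v_r^b)$. These are comodules, because $v_r$ is invariant modulo $\fp_r$ and $b$ is a power of $p$. The submodule of $\cN^h$ killed by $p,v_1^b,\dots,v_{h-1}^b$ is a shift of $B_{h-1}$, and it contains $S_t$ for $t\leq X$. On this subcomodule, $\Gk$ is the composite of connecting maps
\[H^0(B_{h-1})\to H^1(B_{h-2})\to\dots\to H^{h-1}(B_0)\to H^h(\BP_\ast).\]
All the shifts in degree here are $O(X)$ and independent of $t$.

For $1\leq r<h$, the kernel of the map out of $H^{h-1-r}(B_r)$ is a quotient of $H^{h-1-r}(B_{r-1})$. The long exact sequences for $v_1^b,\dots,v_{r-1}^b$ bound the dimension of this group by that of a sum of $2^{r-1}$ shifted copies of groups $H^s(B_0)$, with $s\leq(h-1-r)+(r-1)=h-2$. The kernel of the last map is $H^{h-1}(\BP_\ast)/p$. By Theorem \ref{thm:upper}, each of these $h$ kernels has total dimension $O(X\log^{h-2}X)$ in the relevant degrees. So the same holds for the kernel of $\Gk$ on $\bigoplus_{t\leq X}S_t$.

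Finally, the subgroup of $H^{h,t}(\BP_\ast)$ killed by differentials has a filtration whose quotients are subquotients of the groups $H^{h-r,t-r+1}(\BP_\ast)$, for $2\leq r\leq h$. By Theorem \ref{thm:upper}, the sum of its ranks over $t\leq X$ is also $O(X\log^{h-2}X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $t=d+h$. The condition $d\equiv-h$ modulo $q$ says that $t=2(p-1)u$ for a multiple $u$ of $m$. By Lemma \ref{lm:indep} and Proposition \ref{pr:count}, there is $c>0$ such that $\dim S_t\geq2c(\log X)^{h-1}$ for all but $O(X^{1-\delta})$ of these $t\leq X+h$. By Proposition \ref{pr:kernel}, we have $\varepsilon(t)\leq c(\log X)^{h-1}$ for all but $O(X/\log X)$ values of $t\leq X+h$. For the remaining $t$, the image of $S_t$ in $E_\infty^{h,t}$ has rank at least $c(\log X)^{h-1}$. This image is spanned by the classes of the elements $g_J$, each of which is the first member of the periodic family defined by $f_h$. This proves (1).

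If $h\geq3$, then $\TMF\otimes Z_{h-1}=0$, since $\TMF$ is $E(2)$-local and $Z_{h-1}$ has type $h$. So the subgroup of $\pi_d\Sph$ generated by the $g_J$ maps to zero in $\pi_d\TMF$. Its rank is at least that of its image in $E_\infty^{h,d+h}$. To obtain (2), apply this to $q$ consecutive heights $h>A+2$, which cover all residues of $d$ modulo $q$.
\end{proof}

\subsection{Further questions}
Our argument loses degrees in two places. Some integers have few admissible representations, and Theorem \ref{thm:upper} is only an estimate on average.

\begin{question}
Does $\rank\pi_d\Sph_{(2)}$ tend to infinity with $d$? This would prove the conjecture of Wang--Xu in all but finitely many dimensions.
\end{question}

\begin{question}
What is the least possible value of $C_1$ in Theorem \ref{thm:A}? A good explicit value, starting from the self maps in \cite{BHHM1,BMQ}, would name the congruence classes which occur.
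\end{question}

\begin{question}
For $h\geq3$ and large $C$, is $g_J$ nonzero for every $C$-admissible sequence $J$? Is it nonzero $K(h)$-locally?
\end{question}

\end{document}
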